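\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\divi}{div}
\def\pr{{\rm pr}}
\def\red{{\rm red}}
\def\cA{{\mathcal A}} \def\cB{{\mathcal B}} \def\cD{{\mathcal D}}
\def\cE{{\mathcal E}} \def\cM{{\mathcal M}} \def\cO{{\mathcal O}}
\def\bA{{\mathbb A}} \def\bP{{\mathbb P}}
\def\step#1{\medskip\noindent{\em #1.}}

\begin{document}

\begin{center}
{\bf\Large Automorphism groups of varieties as ind-schemes}

\bigskip
{\em Claude. Autonomous unpublished manuscript}

\bigskip
{\bf Abstract}
\end{center}

Let $X$ be a scheme of finite type over a field. We prove that the automorphism functor of $X$ is an ind-scheme: it is the increasing union of a sequence of closed subschemes of finite type. In particular, the automorphism group of any algebraic variety has a universal structure of ind-group. This answers a question asked by Shafarevich in 1966; the answer was known for proper and for affine varieties. The main point is that a family of automorphisms of a separated scheme, parametrised by a punctured curve, extends across the puncture as soon as its limit is birational. We also deduce that $\Aut(X)$ is closed in $\Bir(X)$ for every irreducible variety $X$.

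\section{Introduction}

This article is about the automorphism group of a variety which need not be complete or affine. Let $k$ be a field and $X$ a $k$-scheme of finite type. A {\em family of automorphisms} of $X$ parametrised by a $k$-scheme $T$ is a $T$-automorphism of $X\times T$. These families are the $T$-points of a group functor $\Aut_X$. Two cases are classical. If $X$ is proper, then $\Aut_X$ is a group scheme locally of finite type (Matsumura and Oort \cite{MO}). If $X$ is an affine variety, the group is often infinite-dimensional, and it is an {\em ind-group}, that is, a group which is an increasing union of varieties, each closed in the next. This goes back to Shafarevich \cite{Sh} for affine space; see \cite{KM} and \cite[Theorem~5.1.1]{FK} for arbitrary affine varieties.

In the paper where he introduced these groups, Shafarevich asked the following question (\cite[\S3]{Sh}, see also \cite[\S2.2]{Bl}):
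\begin{quote}
Can one introduce a universal structure of an infinite-dimensional group in the group of all automorphisms (resp.\ all birational automorphisms) of arbitrary algebraic variety?
\end{quote}
For birational automorphisms the answer is negative, already for $\bP^2$, by a theorem of Blanc and Furter \cite{BF}. For automorphisms the question has, to our knowledge, remained open, even for smooth quasi-projective varieties.

Neither of the classical constructions applies in general. The first one uses the Hilbert scheme of $X\times X$. The second one realises automorphisms as pairs of mutually inverse endomorphisms, but the endomorphisms of $\bA^2\setminus\{0\}$ already fail to form an ind-variety (see~\ref{endomorphisms}). The answer is nevertheless positive, with no hypothesis on the singularities of $X$ or on the field.

\bigskip
\noindent{\bf Theorem A.} {\em Let $X$ be a scheme of finite type over a field $k$. There is an increasing sequence $Y_1\subset Y_2\subset\cdots$ of closed subfunctors of $\Aut_X$, each representable by a $k$-scheme of finite type, such that
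$$\Aut_X(T)=\bigcup_n Y_n(T)$$
for every quasi-compact $k$-scheme $T$. Moreover, the varieties $(Y_n\otimes\bar k)_\red$ are quasi-projective.}

\bigskip
\noindent{\bf Corollary.} {\em Let $X$ be a variety over an algebraically closed field.

{\rm (i)} The group $\Aut(X)$ has a unique structure of ind-variety for which the morphisms from a variety $T$ to $\Aut(X)$ are the families of automorphisms parametrised by $T$. With this structure, $\Aut(X)$ is an ind-group.

{\rm (ii)} If $X$ is irreducible, then $\Aut(X)$ is closed in $\Bir(X)$ for the Zariski topology.}

\bigskip
The obstruction found by Blanc and Furter comes from birational maps of high degree which degenerate to the identity. The heart of our proof is that automorphisms cannot degenerate in such a way. Let us call a closed subscheme $G\subset X\times X$ {\em non-degenerate} if it has a locally closed subscheme $\Omega$ such that the two projections $\Omega\to X$ are \'etale, and the image of each contains all the associated points of $X$. This holds if $G$ contains the graph of an automorphism. If $X$ is an irreducible variety, it holds if $G$ contains the graph of a birational map.

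\bigskip
\noindent{\bf Theorem B.} {\em Let $X$ be a separated scheme of finite type over an algebraically closed field. Let $C$ be a smooth connected curve, $0\in C$ a closed point, and $g$ a family of automorphisms of $X$ parametrised by $C\setminus\{0\}$. Let $\Gamma\subset X\times X\times C$ be the schematic closure of the graph of $g$. If the fibre $\Gamma_0$ is non-degenerate, then $g$ extends to a family of automorphisms parametrised by $C$.}

\bigskip
Theorem~B allows us to enlarge any family into one which is proper over $\Aut_X$. The image of such a family can then be constructed as a scheme, by restricting automorphisms to finite subschemes of $X$.

For arbitrary varieties, the closest earlier result is Ramanujam's theorem \cite{Ram} that connected finite-dimensional subgroups of $\Aut(X)$ are algebraic groups. It was recently extended to reducible varieties by Cantat, Kraft, Regeta and van Santen \cite{CKRS1}. In their study of solvable subgroups \cite{CKRS2}, the same authors have an ind-group at their disposal when $X$ is affine, and work directly with families otherwise. Regeta, Urech and van Santen \cite{RUS} exhaust $\Bir(X)$ by closed subsets which are images of varieties; by \cite{BF}, these subsets cannot in general be made into varieties compatibly with families.

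Several techniques used below are not ours. Ramanujam observed that finitely many points of $X$ suffice to distinguish the members of a family. We use the scheme-theoretic form of this argument given by Romagny \cite[Lemma~4.2.3]{Ro}, as well as his construction of a schematic image as a projective limit over finite subschemes \cite[Lemma~4.3.1]{Ro}, carried out there for a finite flat family over a discrete valuation ring. Flat families of graphs of birational maps were studied by Hanamura \cite{Ha}. Theorem~B is in the spirit of the theorem of Matsusaka and Mumford \cite{MM} on isomorphisms of polarised varieties. Its proof moves a divisor with affine complement in a linear system, a device familiar from Raynaud's work \cite{Ra} (see also \cite{Bo}).

\subsection{Overview of the article}

Section~\ref{complements} contains elementary facts on families and on finite subschemes. In section~\ref{limits} we prove Theorem~B, first for normal varieties (proposition~\ref{normal_case}) and then in general, and we use it to complete families (proposition~\ref{completion}). In section~\ref{representability} we construct the image of a family when $X$ is separated and $k$ is algebraically closed (theorem~\ref{image}). We then remove these two assumptions and prove Theorem~A and the Corollary. Section~\ref{examples} shows that Theorem~A fails for endomorphisms, and fails over a discrete valuation ring.

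\subsection{Notations and conventions}

Except in lemma~\ref{any_field}, in the proof of Theorem~A and in~\ref{dvr}, the field $k$ is algebraically closed. Products are taken over $k$. A {\em variety} is a reduced separated $k$-scheme of finite type. A {\em pointed curve} $(C,0)$ is a smooth connected curve with a closed point, and we put $C^\circ=C\setminus\{0\}$. If $U$ is a dense open subset of an irreducible variety $T$ and $t\in T(k)$, there are a pointed curve and a morphism $C\to T$, possibly constant, sending $0$ to $t$ and $C^\circ$ into $U$.

We write $F=\Aut_X$. This functor is an fpqc sheaf, and it commutes with filtered direct limits of $k$-algebras (\cite{EGA}~IV.8.8.2). We identify a family $g\in F(T)$ with a morphism $T\to F$, and write $g_t$ for its member at $t$. Its graph is a subscheme of $X\times X\times T$, and $p_1,p_2$ are the two projections to $X\times T$. A {\em closed subscheme of $F$} is a scheme $Y$ with a morphism $Y\to F$ such that $Y\times_FB\to B$ is a closed immersion for all $B\to F$. It is enough to test this for $B$ of finite type. A {\em finite subscheme} of $X$ is a closed subscheme which is finite over $k$.

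\tableofcontents

\section{Complements on families}\label{complements}

\subsection{Two standard facts}

\begin{lemm}\label{fibrewise}
Let $B$ be a $k$-scheme of finite type and $u\colon P\to Q$ a morphism of flat $B$-schemes of finite type. If $b\in B(k)$ and $u_b$ is an isomorphism, then $u$ is \'etale along $P_b$. If this holds for all $b\in B(k)$, then $u$ is an isomorphism.
\end{lemm}

\begin{proof}
The first claim is the fibrewise criterion \cite{EGA}~IV.17.8.2. In the second case $u$ is \'etale and bijective on $k$-points, hence an isomorphism.
\end{proof}

\begin{lemm}\label{complement}
The complement of a nonempty affine open subset $V$ of an irreducible normal variety $X$ is empty or of pure codimension one.
\end{lemm}

\begin{proof}
Let $\eta$ be a generic point of $X\setminus V$. The punctured spectrum of $\cO_{X,\eta}$ is the preimage of $V$, so it is affine because $X$ is separated. If $\dim\cO_{X,\eta}\geq2$, its ring of functions is $\cO_{X,\eta}$ by normality, which is absurd.
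\end{proof}

\subsection{Testing on finite subschemes}

Here $X$ and $B$ are $k$-schemes of finite type, and $\pr$ denotes the projection to $B$. The finite subschemes of $X$ form a filtered set under inclusion. The next two lemmas are the versions over a field of the density and noetherianity arguments of \cite[Theorem~3.2.4 and Lemma~4.2.3]{Ro}.

\begin{lemm}\label{density}
Let $\cM$ be a quasi-coherent sheaf on $B$, let $W\subset X\times B$ be open, and let $m\in\Gamma(W,\pr^*\cM)$. If the restriction of $m$ to $W\cap(Z\times B)$ is zero for all finite subschemes $Z\subset X$, then $m=0$.
\end{lemm}

\begin{proof}
Since $W$ is noetherian, $m$ is a section of $\pr^*\cM_0$ for some coherent subsheaf $\cM_0\subset\cM$. The projections $Z\times B\to B$ are flat, so the hypothesis remains true with $\cM_0$ in place of $\cM$. At a closed point $(x,b)$ of $W$, the germ of $m$ then lies in ${\mathfrak m}_x^n(\pr^*\cM_0)_{(x,b)}$ for all $n$. It vanishes by Krull's intersection theorem.
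\end{proof}

\begin{lemm}\label{detection}
Let $E\subset X\times B$ be a closed subscheme. There are a closed subscheme $B_0\subset B$ and a finite subscheme $Z\subset X$ such that, for any morphism $B'\to B$, the following are equivalent:
{\rm (a)} $B'\to B$ factors through $B_0$;
{\rm (b)} $E_{B'}=X\times B'$;
{\rm (c)} $E_{B'}\supset Z\times B'$.
\end{lemm}

\begin{proof}
For a given $Z$, condition (c) defines a closed subscheme $B_Z\subset B$: its equations are the coordinates, in a basis of $\cO(Z)$, of the equations of $E\cap(Z\times B)$. The subschemes $B_Z$ decrease as $Z$ grows. As $B$ is noetherian, they are all equal to the same $B_0$ for $Z$ large. Local equations of $E_{B_0}$ vanish on $Z\times B_0$ for every $Z$, so they are zero by lemma~\ref{density}. For $Z$ large we obtain (a)~$\Rightarrow$~(b)~$\Rightarrow$~(c)~$\Rightarrow$~(a).
\end{proof}

Assume that $X$ is separated. Applying lemma~\ref{detection} to the equaliser of two families, we see that for two morphisms $T\to F$ and $B\to F$ from schemes of finite type, $T\times_FB$ is a closed subscheme of $T\times B$.

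Let $Z\subset X$ be a finite subscheme with $r$ points. The functor $\Hom(Z,X)$ is representable by a scheme which is affine and of finite type over $X^r$. Indeed, we may assume that $Z$ has one point. The question is then local on $X$, and it is clear for $X$ affine. In particular $\Hom(Z,X)$ is separated.

\section{Limits of automorphisms}\label{limits}

\subsection{The case of normal varieties}

\begin{prop}\label{normal_case}
Let $X,X'$ be irreducible normal varieties, $(C,0)$ a pointed curve, and $g\colon X\times C^\circ\to X'\times C^\circ$ an isomorphism over $C^\circ$. Assume that the birational map $g$ identifies the local rings of $X\times C$ and $X'\times C$ at the generic points of $X\times\{0\}$ and $X'\times\{0\}$. Then $g$ extends to an isomorphism $X\times C\to X'\times C$.
\end{prop}

\begin{proof}
By assumption, $g$ induces a bijection between the prime divisors of the normal varieties $X\times C$ and $X'\times C$, compatible with the valuations. We denote by $g^*$ and $g_*$ the resulting maps on Weil divisors and on rational functions. By symmetry, it is enough to fix $x\in X(k)$ and to prove that the rational map $X\times C\dashrightarrow X'$ given by $g$ is defined at $(x,0)$.

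Choose an affine open subset $V\subset X'$ such that the open set
$$C_x=\{s\in C^\circ : g_s(x)\in V\}$$
is nonempty. Let $D$ be the reduced divisor $X'\setminus V$ (lemma~\ref{complement}). Let $\bar C$ be the smooth completion of $C$, and let $\cD\subset X\times\bar C$ be the closure of $g^{-1}(D\times C^\circ)$. The divisor $g^*(D\times C)$ might a priori pass through $(x,0)$. We shall move a multiple of it away from this point.

\step{First step: a linear equivalence on the curve}
Let $m$ be an integer larger than twice the genus of $\bar C$. The sheaf $\cO_{\bar C}(m\cdot0)$ is generated by its sections, so it has a section which vanishes at no point of the finite set $\bar C\setminus C_x$. It also has no $H^1$. Hence, for a small affine neighbourhood $B\subset C$ of $0$, this section extends to a section of $\cO(m\Delta)$ on $\bar C\times B$, where $\Delta$ is the graph of the inclusion $B\to\bar C$. Let $E$ be its divisor of zeros. After shrinking $B$, we have $E\subset C_x\times B$. Then $E$ is finite and flat over $B$, and
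$$E-m\Delta=\divi(\varphi)$$
for a rational function $\varphi$ on $\bar C\times B$.

\step{Second step: a linear equivalence on $X\times B$}
Each irreducible component of $\cD\times B$ dominates $\bar C\times B$, so we may pull back $\varphi$ to it. We push forward the resulting principal divisors by the proper map $\cD\times B\to X\times B$, which forgets the coordinate in $\bar C$. The result is a principal divisor (\cite{Fu}, Proposition~1.4).

The pullback of $\Delta$ maps isomorphically onto $\cD\cap(X\times B)$, which is the divisor $g^*(D\times B)$. The pullback of $E$ is $\cD\times_{\bar C}E$. It is finite over $X\times B$, and it is isomorphic to $D\times E$ because $E$ lies over $C^\circ$. So we obtain a rational function $h$ on $X\times B$ with
$$\divi(h)=\cE-m\,g^*(D\times B),$$
where $\cE$ is effective and all its components dominate $B$. Moreover, the complement $W$ of $\Supp\cE$ has fibres
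$$W_b=\bigcap_{s\in E_b}g_s^{-1}(V)\qquad(b\in B(k)).$$
These are finite intersections of affine open subsets of $X$, hence they are affine. They contain $x$, since $E_b\subset C_x$. In particular $(x,0)\in W$.

\step{Third step: a linear system on $X'$}
The function $h'=g_*h$ has divisor $g_*\cE-m(D\times B)$. Therefore
$$h'\in H^0(X',\cO(mD))\otimes_k\cO(B).$$
Let $b\neq0$ be a closed point of $B$, and let $h'_b\in H^0(X',\cO(mD))$ be the value of $h'$ at $b$. On the smooth locus of $X'$, the sheaf $\cO(mD)$ is invertible, and the zero locus of the section $h'_b$ is the complement of $g_b(W_b)$. Thus $h'_b\ne0$, and the closed sets $\Supp(\divi(h'_b)+mD)$ and $X'\setminus g_b(W_b)$ agree on the smooth locus. Both are empty or of pure codimension one, the second one by lemma~\ref{complement}. So they are equal, and the effective divisor $\divi(h'_b)+mD$ has affine complement.

The sections $h'_b$ with $b\neq0$ span a finite-dimensional vector space. Choose among them a basis $\sigma_1,\dots,\sigma_r$ of this space. Since $B\setminus\{0\}$ is dense in $B$, we can write
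$$h'=\sum_ja_j\sigma_j\qquad\text{with }a_j\in\cO(B).$$
Put $D_j=\divi(\sigma_j)+mD$ and $V_j=X'\setminus\Supp D_j$. Each $V_j$ is affine.

\step{Fourth step: conclusion}
The rational function $\psi_j=g^*(\sigma_j/h')$ has divisor $g^*(D_j\times B)-\cE$. By normality it is regular on $W$. Since $\sum a_j\psi_j=1$, one of the $\psi_j$ is invertible on a neighbourhood $W'\subset W$ of $(x,0)$. For this $j$, the divisor $g^*(D_j\times B)$ does not meet $W'$. If $f\in\cO(V_j)$, the poles of $g^*f$ are contained in $g^*(D_j\times B)$, so $g^*f$ is regular on $W'$. Thus $g^*\cO(V_j)\subset\cO(W')$. As $V_j$ is affine, $g$ is given on $W'$ by a morphism to $V_j$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem B]
Let $X_1,\dots,X_r$ be the irreducible components of $X$ with their reduced structure, and let $\xi_i$ be their generic points. The family $g$ maps $X_i\times C^\circ$ onto $X_{\tau(i)}\times C^\circ$ for some permutation $\tau$. The irreducible components of $\Gamma$ are the closures $\Gamma_i\subset X_i\times X_{\tau(i)}\times C$ of the graphs of these maps. We give them the reduced structure. Let $\Omega\subset\Gamma_0$ be as in the definition of non-degeneracy.

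\step{First step: $g$ extends on the normalisation}
Fix $i$ and choose $\omega\in\Omega$ whose first projection is $\xi_i$. Since both projections of $\Omega$ are \'etale, $\omega$ is a generic point of $\Omega$, and its second projection is a generic point of $X$. If $\omega\in\Gamma_j$, then $\xi_i\in X_j$ and so $j=i$. It follows that the second projection of $\omega$ is $\xi_{\tau(i)}$.

Inside the function field of $\Gamma_i$, the local ring $\cO_{\Gamma_i,\omega}$ therefore dominates the local ring of $X_i\times C$ at $(\xi_i,0)$ and that of $X_{\tau(i)}\times C$ at $(\xi_{\tau(i)},0)$. These two are discrete valuation rings of the function field, so the three rings are equal.

Let $\nu\colon\tilde X\to X$ be the normalisation of $X_\red$. Since $C$ is smooth, $g$ lifts to a family of automorphisms of $\tilde X$ parametrised by $C^\circ$. Proposition~\ref{normal_case} applies to each component and shows that this family extends to $\tilde g\in\Aut_{\tilde X}(C)$.

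\step{Second step: the projections of $\Gamma$ are finite}
The morphism $\tilde X\times C\to X\times X\times C$ given by $(x,c)\mapsto(\nu(x),\nu(\tilde g_c(x)),c)$ has finite composites with $p_1$ and $p_2$. In particular it is finite, and its image is the underlying set of $\Gamma$. Hence the separated morphisms $p_1,p_2\colon\Gamma\to X\times C$ are universally closed and have finite fibres. So they are finite.

\step{Third step: they are isomorphisms}
We use a divisibility argument as in \cite[Proposition~3.1.5]{Ro}. Shrinking $C$, we may assume that the point $0$ is defined by a function $\pi$. Put $\cB=p_{1*}\cO_\Gamma$. This coherent sheaf has no $\pi$-torsion. The map $u\colon\cO_{X\times C}\to\cB$ is an isomorphism over $C^\circ$, hence it is injective and its cokernel is killed by a power of $\pi$.

The first projection $\Omega\to X$ is flat and its image contains the associated points, so it is schematically dominant. It factors through $\Gamma_0$, so $u$ is injective modulo $\pi$. Now if $\pi\beta=u(\alpha)$ for local sections $\alpha$ and $\beta$, then $\alpha=\pi\alpha'$ and $\beta=u(\alpha')$. Thus the cokernel of $u$ has no $\pi$-torsion, and it vanishes. This shows that $p_1\colon\Gamma\to X\times C$ is an isomorphism. The same argument applies to $p_2$, and $p_2p_1^{-1}$ extends $g$.
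\end{proof}

\subsection{Completing a family}

We recall the flattening theorem of Raynaud and Gruson (\cite{RG}, I.5.2.2). If a morphism of finite type to a noetherian scheme is flat over an open subset $U$, then its strict transform under a suitable blowing-up, with centre disjoint from $U$, is flat. The morphism need not be proper.

\begin{prop}\label{completion}
Assume that $X$ is separated. Let $T$ be a $k$-scheme of finite type and $g\in F(T)$. There exist a projective variety $\bar S$, a closed subscheme $\Gamma\subset X\times X\times\bar S$ and an open subset $S\subset\bar S$ with the following properties.
\begin{enumerate}
\item[\rm(1)] Over $S$, the scheme $\Gamma$ is the graph of a family $h\in F(S)$.
\item[\rm(2)] For every $t\in T(k)$ there is $s\in S(k)$ with $g_t=h_s$.
\item[\rm(3)] If $b\in\bar S(k)$ and $\Gamma_b$ contains the graph of an automorphism $u$ of $X$, then $b\in S$ and $h_b=u$.
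\end{enumerate}
\end{prop}

\begin{proof}
Stratifying $T$ and taking disjoint unions, we may assume that $T$ is an irreducible affine variety. Let $\bar S$ be a projective completion of $T$, and let $\Gamma$ be the schematic closure of the graph of $g$. By the flattening theorem, after blowing up $\bar S$ outside $T$ and replacing $\Gamma$ by its strict transform, we may assume that $\Gamma$ is flat over $\bar S$.

Let $b\in\bar S(k)$, and suppose that $\Gamma_b$ is non-degenerate. We claim that $\Gamma_b$ is the graph of an automorphism. Choose a pointed curve $C\to\bar S$ sending $0$ to $b$ and $C^\circ$ into $T$. The pullback of $\Gamma$ to $C$ is flat, so it is the schematic closure of its part over $C^\circ$. The claim follows from Theorem~B.

Now let $\Omega\subset\Gamma$ be the open subset where $p_1$ and $p_2$ are both \'etale. The sets $p_i(\Omega)$ are open in $X\times\bar S$. Define
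$$S=\bigcap_{i=1,2}\ \bigcap_{\xi}\ \pr\Big(p_i(\Omega)\cap\big(\overline{\{\xi\}}\times\bar S\big)\Big),$$
where $\xi$ runs through the finitely many associated points of $X$. This set is open, because the projections $\overline{\{\xi\}}\times\bar S\to\bar S$ are open.

If $b\in S(k)$, then the images of the two projections $\Omega_b\to X$ contain all the points $\xi$. So $\Gamma_b$ is non-degenerate, and it is the graph of an automorphism by the claim. Conversely, if $\Gamma_b$ is the graph of an automorphism, then $\Gamma_b\subset\Omega$ by lemma~\ref{fibrewise}, and $b\in S$. In particular $T\subset S$. By lemma~\ref{fibrewise} again, $p_1$ and $p_2$ are isomorphisms over $S$. This proves (1) and (2).

In the situation of (3), the fibre $\Gamma_b$ is non-degenerate, so it is the graph of an automorphism and $b\in S$. The graph of $h_b$ contains that of $u$, hence $h_b=u$.
\end{proof}

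\section{Representability of the automorphism functor}\label{representability}

\subsection{The image of a family}

\begin{theo}\label{image}
Assume that $X$ is separated. Let $T$ be a $k$-scheme of finite type and $g\in F(T)$. Then $g$ factors through a closed subscheme $Y\subset F$ of finite type. Moreover, $Y$ can be chosen so that the restriction map $Y\to\Hom(Z,X)$ is an immersion for some finite subscheme $Z\subset X$.
\end{theo}

\begin{proof}
Let $\bar S$, $\Gamma$, $S$, $h$ be given by proposition~\ref{completion}. The family $h$ takes no account of the nilpotents of $T$, so we shall work with $T'=S\amalg T$ and with the family $g'\in F(T')$ formed by $h$ and $g$.

\step{First step: choice of a finite subscheme}
Apply lemma~\ref{detection} to the closed subscheme of $X\times(\bar S\times S)$ defined by the condition $(x,h_s(x))\in\Gamma_b$. Together with \ref{completion}(3), it gives a finite subscheme $Z_0\subset X$ such that, for $b\in\bar S(k)$ and $s\in S(k)$,
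\begin{equation}\label{star}
\Gamma_b\text{ contains the graph of }h_s|_{Z_0}\quad\Longrightarrow\quad b\in S\text{ and }h_b=h_s.
\end{equation}
Put $H=\Hom(Z_0,X)$ and let $\rho_0\colon T'\to H$ be the restriction map. Let $I\subset\bar S\times H$ be the closed set of pairs $(b,v)$ such that $\Gamma_b$ contains the graph of $v$. Since $\bar S$ is proper, the image in $H$ of $I\cap((\bar S\setminus S)\times H)$ is closed. Let $H_0\subset H$ be its complement. By (\ref{star}) we have $\rho_0(S)\subset H_0$, and by \ref{completion}(2) we also have $\rho_0(T)\subset H_0$.

The graph of $\rho_0|_S$ is closed in $S\times H_0$. It is contained in $I\cap(\bar S\times H_0)$, which is closed in $\bar S\times H_0$ and contained in $S\times H_0$. Hence this graph is closed in $\bar S\times H_0$, and $S\to H_0$ is proper. Note also the following consequence of (\ref{star}) and \ref{completion}(2): for $t_1,t_2\in T'(k)$,
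\begin{equation}\label{same}
\rho_0(t_1)=\rho_0(t_2)\quad\Longrightarrow\quad g'_{t_1}=g'_{t_2}.
\end{equation}

\step{Second step: a projective system of images}
Let $(Z_\lambda)$ be the filtered family of all finite subschemes containing $Z_0$. Let $H_\lambda\subset\Hom(Z_\lambda,X)$ be the preimage of $H_0$, and let $Y_\lambda$ be the schematic image of the restriction map $\rho_\lambda\colon T'\to H_\lambda$. The morphism $S\to H_\lambda$ is proper, since its composite with the separated morphism $H_\lambda\to H_0$ is proper. Its image is thus closed, and it contains $\rho_\lambda(T)$ by \ref{completion}(2). So $S\to Y_\lambda$ is proper and surjective.

It follows that $Y_\lambda\to Y_0$ is proper. By (\ref{same}) it is injective on closed points, hence finite. Let $q\colon T'\to Y_0$ be the morphism induced by $\rho_0$. Then $Y_\lambda$ is the relative spectrum of a coherent subalgebra $\cA_\lambda$ of the quasi-coherent algebra $q_*\cO_{T'}$. The $\cA_\lambda$ increase with $\lambda$. We let $\cA$ be their union.

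\step{Third step: the family descends to some $Y_\lambda$}
Let $a\colon X\times T'\to X$ be the morphism $(x,t)\mapsto g'_t(x)$, and let $V\subset X$ be an affine open subset. Since $X\times S\to X\times Y_0$ is proper, the image of $(X\times S)\setminus a^{-1}(V)$ is closed. Let $W\subset X\times Y_0$ be its complement. Using (\ref{same}) and the surjectivity of $S\to Y_0$, we see on closed points that $a^{-1}(V)$ is the preimage of $W$ in $X\times T'$.

Let $f\in\cO(V)$. By flat base change, $a^*f$ is a section over $W$ of $\pr^*q_*\cO_{T'}$. For each $\lambda$, the restriction of $a$ to $Z_\lambda\times T'$ factors through the evaluation map $Z_\lambda\times Y_\lambda\to X$. The preimage of $V$ under the latter map is the preimage of $W$, because $T'\to Y_\lambda$ is surjective. Hence the restriction of $a^*f$ to $W\cap(Z_\lambda\times Y_0)$ is a section of the pullback of $\cA_\lambda$.

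Applying lemma~\ref{density} to $\cM=q_*\cO_{T'}/\cA$, we find that $a^*f$ is a section of $\pr^*\cA$. As $W$ is noetherian, it is a section of $\pr^*\cA_\lambda$ for some $\lambda$.

Choose a finite cover of $X$ by affine open subsets $V_i$, and finitely many generators of each algebra $\cO(V_i)$. A single $\lambda$ works for all these generators. Put $Y=Y_\lambda$ and $Z=Z_\lambda$. The preimages of the corresponding sets $W_i$ cover $X\times Y$, and we have obtained morphisms from them to the $V_i$ which induce $a$. These morphisms agree on overlaps, because $X\times T'\to X\times Y$ is schematically dominant and $X$ is separated. They glue to give a $Y$-endomorphism of $X\times Y$. On each closed fibre it is equal to some $h_s$, so it is an automorphism by lemma~\ref{fibrewise}. We thus have a morphism $j\colon Y\to F$ through which $g'$ factors.

\step{Fourth step: $j$ is a closed immersion}
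The composite of $j$ with the restriction map $F\to\Hom(Z,X)$ is the given immersion of $Y$. Indeed, the two maps agree on $T'$, which is schematically dominant over $Y$. In particular $j$ is a monomorphism.

Let $B$ be of finite type and $u\in F(B)$. Then $Y\times_FB$ is a closed subscheme of $Y\times B$, and it maps to $B$ by a monomorphism. It remains to show that this map is proper. By \ref{completion}(3), the closed points of $S\times_FB$ are exactly the closed points $(b,\beta)$ of $\bar S\times B$ such that $\Gamma_b$ contains the graph of $u_\beta$. This is a closed condition by lemma~\ref{detection}. So $S\times_FB$ is closed in $\bar S\times B$, hence proper over $B$. It surjects onto $Y\times_FB$, which is therefore proper over $B$ as well. Finally, a proper monomorphism is a closed immersion (\cite{EGA}~IV.18.12.6).
\end{proof}

\subsection{Quasi-projectivity}

The next result will be needed for descent. We use Benoist's form of the Chevalley--Kleiman criterion \cite{Be}: an irreducible normal variety in which every finite subset lies in an affine open subset is quasi-projective. The argument on orbits is that of Ramanujam \cite{Ram} and Popov \cite{Po}.

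\begin{prop}\label{quasi_projective}
In theorem~\ref{image}, the variety $Y_\red$ is quasi-projective.
\end{prop}

\begin{proof}
We may replace $Y$ by a connected component of $Y_\red$. Let $Y_1,\dots,Y_m$ be its irreducible components. The products $y_1y_1'^{-1}\cdots y_my_m'^{-1}$, with $y_i,y_i'\in Y_i(k)$, form a family $A$ of automorphisms which is parametrised by an irreducible variety and contains the identity. We have $A^{-1}\subset A^m$, so $N=\bigcup_nA^n$ is a group. Each $Y_i(k)$ lies in a single coset $Ny$. As $Y$ is connected, so does $Y(k)$.

Let $x\in X(k)$. The closures of the constructible sets $A^nx$ are irreducible and increase with $n$, so they are equal to $\overline{Nx}$ for $n$ large. Hence $Nx$ contains a dense open subset of its closure. By homogeneity, $Nx$ is the set of $k$-points of a smooth irreducible locally closed subvariety $O\subset X$.

Let $x_1,\dots,x_l\in O(k)$, and let $U\subset O$ be a nonempty affine open subset. For $n$ large, each $A^nx_i$ is dense in $O$. Since $A^n$ is parametrised by an irreducible variety, a general element of $A^n$ sends all the $x_i$ into $U$. So the $x_i$ lie in an affine open subset of $O$, and $O$ is quasi-projective.

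If $Z$ has $r$ points, the map $Y\to X^r$ of evaluation at these points factors through a product $O_1\times\dots\times O_r$ of such orbits. Now $Y$ is a subscheme of $\Hom(Z,X)$, which is affine of finite type over $X^r$. Hence $Y$ is quasi-projective.
\end{proof}

\subsection{Non-separated schemes and arbitrary fields}

Let us call a closed subscheme $Y\subset F$ {\em admissible} if it is of finite type and $(Y\otimes\bar k)_\red$ is quasi-projective. We have shown that if $k$ is algebraically closed and $X$ is separated, then every family parametrised by a scheme of finite type factors through an admissible closed subscheme.

\begin{lemm}\label{nonseparated}
This remains true if $X$ is not separated.
\end{lemm}

\begin{proof}
Let $\Delta$ be the diagonal of $X$. An open subset $U\subset X$ is separated if and only if $U\times U$ does not meet the closed set $\bar\Delta\setminus\Delta$. If $a_j,b_j\in X$ are the projections of the generic points of this set, the condition says that for each $j$, one of $a_j,b_j$ is not in $U$. So every separated open subset lies in one of the finitely many separated open subsets $X\setminus\bigcup_j\overline{\{c_j\}}$, where $c_j\in\{a_j,b_j\}$. Hence $X$ has finitely many maximal separated open subsets $U_1,\dots,U_n$, and they cover $X$.

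We use the following remark. If $P,Q\subset X$ are closed subsets and $u\in F(B)$ with $B$ of finite type, then the condition $u_b(P)\subset Q$ is closed on $B$. Indeed, its complement is the image of an open subset of $P\times B$.

Every automorphism permutes the $U_i$. By maximality, it induces a given permutation $\tau$ if and only if it maps $X\setminus U_i$ into $X\setminus U_{\tau(i)}$ for all $i$. By the remark, $F$ is the disjoint union of finitely many open and closed subfunctors, indexed by the permutations which occur. They are translates of the subgroup $F_1$ which preserves each $U_i$. It is therefore enough to treat a family $T\to F_1$.

Restriction gives a monomorphism $F_1\to\prod_i\Aut_{U_i}$. By the separated case, the image of $T$ lies in a product of admissible closed subschemes of the $\Aut_{U_i}$. Let $Y$ be the schematic image of $T$ in this product, and let $u_i\in\Aut_{U_i}(Y)$ be the corresponding families. By the remark, applied to $u_i$ and to its inverse, $u_i$ preserves $(U_i\cap U_j)\times Y$, since this is true over the image of $T$, which is dense. The families $u_i$ and $u_j$ agree on this open subset, because $U_i\cap U_j$ is separated and $T\to Y$ is schematically dominant. So they glue to a morphism $Y\to F_1$. Its composite with the monomorphism $F_1\to\prod_i\Aut_{U_i}$ is a closed immersion, hence it is a closed immersion.
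\end{proof}

\begin{lemm}\label{any_field}
Let $k$ be any field and $X$ a $k$-scheme of finite type. Every family $T\to F$ with $T$ of finite type factors through an admissible closed subscheme of $F$.
\end{lemm}

\begin{proof}
By lemma~\ref{nonseparated}, the family $T_{\bar k}\to F_{\bar k}$ factors through an admissible closed subscheme. Replacing it by the schematic image of $T_{\bar k}$, we may assume that $T_{\bar k}$ is schematically dominant over it. These data come from morphisms $T_\ell\to Y'\to F_\ell$ over a finite extension $\ell/k$, and we may take $\ell$ so large that $Y'_\red$ is quasi-projective. By fpqc descent, $Y'$ is a closed subscheme of $F_\ell$ and $T_\ell\to Y'$ is schematically dominant.

Consider the two pullbacks of $Y'$ to $\ell\otimes_k\ell$. They are closed subschemes of $F_{\ell\otimes\ell}$, and by flatness $T_{\ell\otimes\ell}$ is schematically dominant over each of them. It factors through their intersection, which is closed in each. So the two pullbacks are equal, and $Y'$ carries a descent datum.

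Every finite subset of $Y'$ lies in an affine open subset, since this holds for $Y'_\red$. For descent along a finite locally free surjection, this condition ensures effectivity (\cite{SGA1}, Expos\'e~VIII, 7.6). Thus $Y'=Y_\ell$ for a $k$-scheme $Y$ of finite type. The two morphisms descend to $T\to Y\to F$, and $Y$ is an admissible closed subscheme of $F$.
\end{proof}

\begin{proof}[Proof of Theorem A]
The scheme $X$ is defined over a countable subfield $k_0\subset k$. Up to isomorphism, there are countably many families of automorphisms of this model parametrised by affine $k_0$-schemes of finite type. Let $T_n\to F$, $n\geq1$, be their base changes to $k$. Since the automorphism functor commutes with filtered direct limits of algebras, every family parametrised by an affine $k$-scheme factors through some $T_n$.

Put $Y_0=\emptyset$. By lemma~\ref{any_field}, we can choose inductively an admissible closed subscheme $Y_n\subset F$ through which $Y_{n-1}\amalg T_n\to F$ factors. A quasi-compact scheme has a finite affine open cover, so any family which it parametrises factors through some $Y_n$.
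\end{proof}

\subsection{Automorphisms of varieties}

Recall that if $X$ is an irreducible variety, a {\em family of birational maps} parametrised by a variety $A$ is an $A$-isomorphism $\theta$ between two open subsets of $X\times A$ which both surject onto $A$. A subset of $\Bir(X)$ is {\em closed} if its preimage in $A(k)$ is closed for every such family (see \cite[\S2.3]{Bl}).

\begin{proof}[Proof of the Corollary]
(i) Put $G_n=(Y_n)_\red$. Each $G_n$ is a closed subvariety of $G_{n+1}$, and Theorem~A gives $F(T)=\bigcup_nG_n(T)$ for every variety $T$. This property determines the ind-variety $\bigcup_nG_n$ up to unique isomorphism. Applied to $T=G_n\times G_n$ and to $T=G_n$, it shows that multiplication and inversion are morphisms.

(ii) Let $\theta$ be a family of birational maps parametrised by $A$, and let $A_0$ be the set of $a\in A(k)$ such that $\theta_a$ is an automorphism. Passing to the irreducible components of the closure of $A_0$, we may assume that $A$ is irreducible and $A_0$ is dense. We must show that $A_0=A(k)$.

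Let $\Gamma\subset X\times X\times A$ be the closure of the graph of $\theta$. Its generic fibre is geometrically integral. So for $a$ in a dense open subset of $A$, the fibre $\Gamma_a$ is integral (\cite{EGA}~IV.9.7.7), and it is then the closure of the graph of $\theta_a$. The set of points over which both projections of $\Gamma$ are isomorphisms is constructible (\cite{EGA}~IV.9.6.1), and we have just seen that it is dense. Hence it contains the generic point, and $\theta$ is a family of automorphisms over a dense open subset $A'\subset A$.

For $a\in A(k)$, choose a pointed curve $C\to A$ sending $0$ to $a$ and $C^\circ$ into $A'$. The limit at $0$ of the graphs over $C^\circ$ contains the graph of the birational map $\theta_a$, so it is non-degenerate. By Theorem~B it is the graph of an automorphism, which must be $\theta_a$.
\end{proof}

\section{Examples}\label{examples}

Both examples rest on Zariski's main theorem: a separated, quasi-finite, birational morphism from an integral scheme to a normal noetherian scheme is an open immersion.

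\subsection{Endomorphisms of the punctured plane}\label{endomorphisms}

Theorem~A is false for endomorphisms. Let $X=\bA^2\setminus\{0\}$ and
$$\varphi_{a,c}(x,y)=(1+ax,\ cx).$$
This formula defines an endomorphism of $X$ if and only if $c\neq0$ or $a=c=0$. Suppose that the endomorphisms of $X$ form an ind-variety whose morphisms from varieties are the families. Let $Y$ be the closure of the image of the family $(\varphi_{a,c})_{c\neq0}$. It is an irreducible variety.

Evaluation at $(1,0)$ extends $a$ and $c$ to regular functions on $Y$. By density, every point of $Y$ is the endomorphism $\varphi_{a,c}$ given by the values of these functions. So $(a,c)\colon Y\to\bA^2$ is injective and birational, hence an open immersion. Its image lies in $\{c\neq0\}\cup\{(0,0)\}$. It contains $(0,0)$, because $(\varphi_{0,t})_{t\in\bA^1}$ is a family of endomorphisms. Such a set is not open, which is a contradiction.

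\subsection{A curve over a discrete valuation ring}\label{dvr}

The base field in Theorem~A cannot be replaced by a discrete valuation ring $R$, even for a smooth scheme with geometrically integral fibres. Let $K$ be the fraction field of $R$ and $\pi$ a uniformiser. Let $X$ be the complement in $\bA^1_R$ of the origin of the special fibre. The translations of $X_K=\bA^1_K$ form a family parametrised by $\bA^1_K$, which is of finite type over $R$. Suppose that it factors through a closed subscheme $Y\subset\Aut_X$ of finite type over $R$. Replacing $Y$ by the schematic image of the family, we may assume that $Y$ is integral.

Evaluation at the section $1\in X(R)$ gives a function $b$ on $Y$, and by density the family parametrised by $Y$ is $x\mapsto x+b$. So $b\colon Y\to\bA^1_R$ is a birational monomorphism, hence an open immersion. The special fibre of $X$ is preserved by no nontrivial translation, so the image of $Y$ meets the special fibre of $\bA^1_R$ in at most the origin. It does contain the origin, because the translation by $\pi$ is an automorphism of $X$. Again, this contradicts openness.

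\end{document}
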